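\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\B}{\mathbb B}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title[Lower bounds of nodal sets in homogenization]{Lower bounds of nodal sets in elliptic periodic homogenization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35B27, 35B05, 35P20.}
\keywords{Homogenization, Nodal sets, Yau's conjecture, Nadirashvili's conjecture, Lagrange interpolation}

\begin{abstract}
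We show that the lower bound in Yau's conjecture holds uniformly in periodic homogenization, in every dimension. The nodal set of a Dirichlet eigenfunction with a large eigenvalue $\lambda$ has measure at least $c\sqrt\lambda$, with $c$ independent of the period $\epsilon$. This is proved for all $\epsilon$ if the coefficients are smooth, and for $\epsilon^2\lambda$ small if they are only bounded and measurable. It follows from a uniform bound of Nadirashvili type, linear in the doubling index, for solutions whose index is at most a small multiple of $1/\epsilon$. The main tool is Lagrange interpolation on the lattice of periods.
\end{abstract}

\maketitle

\section{Introduction}

The size of the nodal set $Z(u)=\{u=0\}$ is a basic measure of how much a solution of an elliptic equation oscillates. For a Laplace eigenfunction with eigenvalue $\lambda$ on a closed smooth manifold of dimension $d$, Yau \cite{Y} conjectured that the Hausdorff measure $\cH^{d-1}(Z(u))$ is comparable to $\sqrt\lambda$. The lower bound
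\begin{align}
\cH^{d-1}(Z(u))\geq c\sqrt\lambda \label{yau}
\end{align}
was proved by Br\"uning \cite{B} for surfaces and by Donnelly and Fefferman \cite{DF} for analytic metrics. For smooth metrics, the bound $c\lambda^{(3-d)/4}$ was obtained in \cite{CM}, see also \cite{SZ}. Logunov \cite{Lo} proved (\ref{yau}) in full.

Logunov's proof goes through a conjecture of Nadirashvili \cite{N}: a harmonic function in the unit ball that vanishes at the center has a nodal set of measure at least a dimensional constant. A solution that grows fast should have more zeros. Logunov, Lakshmi Priya and Sartori \cite{LPS} gave a lower bound that is almost linear in the doubling index. The sharp bound for harmonic functions is the subject of a recent preprint of Wang \cite{W}.

These proofs of (\ref{yau}) in dimensions $d\geq3$ use either analyticity or the monotonicity of the frequency function, and their constants depend on derivatives of the coefficients. They give nothing uniform for a composite medium with coefficients $A(x/\epsilon)$. Uniform upper bounds for nodal sets in this setting were found by Lin and Shen \cite{LS} and made explicit in \cite{KZZ}, \cite{AKS2}. For lower bounds, the closest work known to us is \cite{Lb}. It gives a constant bound in the plane and a non-sharp bound in higher dimensions. To our knowledge, for $d\geq 3$ it has remained open whether (\ref{yau}) holds with a constant independent of $\epsilon$. We show that it does.

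Let $d\geq2$ and
\begin{align}
\cL_\epsilon=-{\rm div}\big(A(x/\epsilon)\nabla\big),\qquad \epsilon>0,
\end{align}
where $A$ is a real, symmetric, measurable matrix with the following properties.

(i) Ellipticity: for some $\Lambda\geq1$ and all $y,\xi\in\R^d$,
\begin{align}
\Lambda^{-1}|\xi|^2\leq A(y)\xi\cdot\xi\leq\Lambda|\xi|^2. \label{ellip}
\end{align}

(ii) Periodicity:
\begin{align}
A(y+k)=A(y)\qquad\mbox{for } y\in\R^d,\ k\in\Z^d.
\end{align}

No continuity is assumed unless we say so. Solutions are real valued, and they are continuous by the De Giorgi--Nash theorem. We write $\B_r(x)$ for a ball, $\B_r=\B_r(0)$, and $Z_s(u)$ for the set of points at distance less than $s$ from $Z(u)$. Our first result is local.

\begin{theorem}\label{th1}
There are positive constants $\delta$, $c$, $n_0$, depending only on $d$ and $\Lambda$, with the following property. Let $0<\epsilon\leq1$, let $u$ be a bounded solution of $\cL_\epsilon u=0$ in $\B_1$, and set $M(r)=\sup_{\B_r}|u|$. Assume that
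\begin{align}
0<M(1)\leq e^{\delta/\epsilon}M(1/4), \label{growth}
\end{align}
and let $n=\ln\frac{M(1/2)}{M(1/4)}$. If $u(0)=0$ or $n\geq n_0$, then
\begin{align}
\cH^{d-1}(Z(u)\cap\B_1)\geq c(1+n)\quad\mbox{and}\quad |Z_\epsilon(u)\cap\B_1|\geq c\,\epsilon(1+n). \label{local}
\end{align}
\end{theorem}

In particular, Nadirashvili's bound holds uniformly in $\epsilon$ under (\ref{growth}). For constant $A$ the condition (\ref{growth}) is void, since $\epsilon$ is arbitrary. We claim no novelty in that case.

\begin{remark}
The order $1/\epsilon$ in (\ref{growth}) is optimal for the second inequality in (\ref{local}) when $d\geq4$. Filonov \cite{F} constructed a H\"older continuous elliptic matrix $a$ on $\R^{d-1}$ and a compactly supported $\phi\neq0$ with $-{\rm div}(a\nabla\phi)=\mu\phi$. After a dilation, a translation and a change of $a$ away from the support of $\phi$, we may assume that $a$ is periodic and $\phi(0)=1$. For $A={\rm diag}(a,1)$, the function
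$$u(x',x_d)=1-\phi(x'/\epsilon)e^{\sqrt\mu\,x_d/\epsilon}$$
is a solution with $u(0)=0$. For small $\epsilon$ it satisfies (\ref{growth}) with a large constant in place of $\delta$, while $|Z_\epsilon(u)\cap\B_1|\leq C\epsilon^{d-1}$. We do not decide whether the first inequality in (\ref{local}) needs (\ref{growth}).
\end{remark}

Next we consider eigenfunctions in a bounded $C^2$ domain $\Omega$,
\begin{align}
\cL_\epsilon u=\lambda u\quad\mbox{in }\Omega,\qquad u\in H_0^1(\Omega),\quad u\neq0. \label{eigen}
\end{align}
Here no assumption on the growth of $u$ is needed.

\begin{theorem}\label{th2}
There are positive constants $\kappa_0$, $\lambda_0$, $c$, depending only on $A$ and $\Omega$, such that every solution of (\ref{eigen}) with $\lambda_0\leq\lambda\leq\kappa_0^2\epsilon^{-2}$ satisfies
\begin{align}
\cH^{d-1}(Z(u)\cap\Omega)\geq c\sqrt\lambda. \label{global}
\end{align}
\end{theorem}

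For larger $\lambda$ the wavelength is at most a multiple of the period, and Logunov's theorem can be used inside each cell. Thus we cover the whole spectrum above $\lambda_0$.

\begin{corollary}\label{cor1}
Assume in addition that $A\in C^\infty$. There are $\lambda_0$ and $c>0$, depending only on $A$ and $\Omega$, such that (\ref{global}) holds for all $\epsilon>0$ and all solutions of (\ref{eigen}) with $\lambda\geq\lambda_0$.
\end{corollary}

The same method shows that, at the scale of the period, linear dependence on the doubling index is the true order in every periodic medium.

\begin{theorem}\label{th3}
There are $\theta\in(0,1/4)$ and $C$, depending only on $d$ and $\Lambda$, such that every bounded solution of $\cL_\epsilon u=0$ in $\B_1$ with $M(\theta)>0$ satisfies
$$|Z_\epsilon(u)\cap\B_\theta|\leq C\epsilon\Big(1+\ln\frac{M(1)}{M(\theta)}\Big).$$
\end{theorem}

Our starting point is the idea of Kenig and Zhu \cite{KZ}, who followed Guadie and Malinnikova \cite{GM}, that Lagrange interpolation can replace analyticity in periodic homogenization. They interpolate the homogenized Poisson kernel at Chebyshev nodes and obtain a three-ball inequality with an error term. We put the nodes on the lattice of periods and interpolate the restrictions of the solution to the cells. There is then no error term, and the polynomial stays bounded in a complex neighborhood. This rests on Cauchy type estimates for lattice differences, which also underlie the large-scale analyticity of Armstrong, Kuusi and Smart \cite{AKS}.

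The logarithm of the norm of this polynomial is plurisubharmonic. As in \cite{DF}, it follows that $u$ has bounded doubling on most small balls. We then show that fast growth forces a fixed proportion of these balls to contain zeros. The reduction to a region of stable growth has the same role as in \cite{Lo}, \cite{LPS}, and we carry it out by a maximization in the manner of Wiman and Valiron. For eigenfunctions, (\ref{growth}) comes from a Carleman type argument near the boundary.

Section 2 collects the facts that we need about solutions, subharmonic functions and Bloch waves. The theorems and the corollary are proved in Section 3. Positive constants $C$ and $c$ may change at each occurrence and never depend on $\epsilon$, $\lambda$ or $u$.

\section{Preliminaries}

Translations of $A$ preserve (i) and (ii), so we move the origin freely. We use the local boundedness, H\"older and Harnack estimates of \cite[Chapter 8]{GT}. They hold at all scales with constants depending on $d$ and $\Lambda$. The first lemma is standard and does not use periodicity.

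\begin{lemma}\label{sign}
Let $u$ be a bounded solution of $\cL_\epsilon u=0$ in $\B_{2r}(x)$ with a zero in $\B_r(x)$. Suppose that $0<\sup_{\B_{2r}(x)}|u|\leq T\sup_{\B_r(x)}|u|$. Then, with $c=c(d,\Lambda,T)$ and $0<s\leq4r$,
$$\cH^{d-1}(Z(u)\cap\B_{2r}(x))\geq cr^{d-1},\qquad |Z_s(u)\cap\B_{2r}(x)|\geq csr^{d-1}.$$
\end{lemma}

\begin{proof}
Let $S=\sup_{\B_r(x)}|u|$ and $S_\pm=\sup_{\B_{3r/2}(x)}u^\pm$. The Harnack inequality for $S_-+u$ and $S_+-u$, used at the zero of $u$, gives $S\leq CS_\pm$. By the H\"older estimate, $\B_{2r}(x)$ contains two balls $\B_{cr}(x_\pm)$ on which $\pm u>0$. For $y\perp x_+-x_-$ with $|y|<cr$, the segment from $x_-+y$ to $x_++y$ contains a zero. Hence a projection of $Z(u)\cap\B_{2r}(x)$ contains a disc of radius $cr$. Moreover, each segment meets $Z_s(u)$ in length at least $\min(s,cr)$.
\end{proof}

We turn to subharmonic functions. Let $\psi\leq1$ be subharmonic in the half disc $\{|z|<\rho,\ \im z>0\}$, where $\rho=2$ or $3$. Suppose that $\limsup_{y\downarrow0}\psi(t+iy)\leq0$ for $t\in(-\rho,\rho)\setminus E$. Majorizing $\psi^+$ by its Poisson integral gives
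\begin{align}
\psi(x+iy)\leq C\big(y+|E|/y\big)\qquad\mbox{for } |x|\leq\rho-1,\ 0<y\leq1/2. \label{hm}
\end{align}

\begin{lemma}\label{one}
Let $v\leq0$ be subharmonic in $\{|z|<20\}$, and let $v(t_0)\geq-n$ for some $t_0\in[-3,3]$ and $n>0$. The following hold with absolute constants.

(a) $\int_{-3}^3|v|\,dt\leq Cn$.

(b) For $0<\ell\leq1$ and $a>0$,
$$\big|\{t\in[-3,3]:\ \sup_{w\in\C,\,|w|\leq\ell}v(t+w)>v(t)+a\}\big|\leq Cn\ell/a.$$

(c) If $t_0=0$ and $0<\gamma\leq1$, then $|\{t\in[-2,2]: v(t)\geq v(0)-\gamma n\}|\geq c\gamma^2$.

(d) Let $0<s\leq\eta\leq1/4$. Suppose that $|v(t+s)-v(t)|\leq\eta ns$ for all $t\in[-3,3]$ outside a set of measure at most $\eta$. Then
$$\int_{-2}^2\big(\sup_{[-2,2]}v-v(t)\big)\,dt\leq Cn\eta^{1/3}.$$
\end{lemma}

\begin{proof}
By the Riesz decomposition \cite{R} and the Harnack inequality,
$$v(z)=\int\ln|z-\zeta|\,d\mu(\zeta)+h(z)\qquad\mbox{for }|z|<9,$$
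where $\mu\geq0$ is carried by $\{|\zeta|\leq10\}$ and has mass at most $Cn$, and $h$ is harmonic with $|h|\leq Cn$. This gives (a).

Let $H$ be the holomorphic extension of $h|_{(-8,8)}$, so that $|H|+|H'|\leq Cn$ for $|z|<8$. Put $\zeta^*=\re\zeta-i|\im\zeta|$ and, for $\im z>0$ and $y\geq 0$,
$$V(z)=\int\log(z-\zeta^*)\,d\mu+H(z),\qquad f=\re V,\qquad p_y(t)=\int\ln|t+iy-\zeta^*|\,d\mu.$$
On the real axis $v=p_0+h$. As $y\downarrow0$, $p_y$ decreases to $p_0$, and direct integration gives
\begin{align}
\int_\R(p_y-p_0)\,dt=\pi y\,\mu(\C). \label{mass}
\end{align}
Hence $f(t+iy)\to v(t)$, and for $|t|\leq3$ and $0<y\leq1$,
\begin{align}
v(t)\leq f(t+iy)+Cny,\qquad\int_{-3}^3|f(t+iy)-v(t)|\,dt\leq Cny. \label{lift}
\end{align}

To prove (b), note that $|t+w-\zeta|\leq|t+\re w+i\ell-\zeta^*|$ for $|w|\leq\ell$. Taylor's formula for $p_\ell$ then yields
$$v(t+w)-v(t)\leq Cn\ell+(p_\ell-p_0)(t)+\ell|p_\ell'(t)|+C\ell^2\int\frac{d\mu}{|t+i\ell-\zeta^*|^2}.$$
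The first, second and fourth terms have norm at most $Cn\ell$ in $L^1(-3,3)$. The function $p_\ell'$ is the Hilbert transform of $\int(\ell+|\im\zeta|)|t+i\ell-\zeta^*|^{-2}d\mu$, whose $L^1(\R)$ norm is $\pi\mu(\C)$. Now (b) follows from the Chebyshev inequality and the weak $(1,1)$ bound for the Hilbert transform.

Let $E$ be the set in (c). We apply (\ref{hm}) with $\rho=2$ to $(f-v(0)+\gamma n)/(Cn)$ and use (\ref{lift}) at $t=0$. This gives $\gamma\leq C(y+|E|/y)$. Taking $y=\gamma/(2C)$ proves (c).

For (d), observe that $\im V'\leq Cn$, because $\im(z-\zeta^*)>0$. Thus, for a large constant $C_1$, the holomorphic function
$$W(z)=C_1+i\,\frac{V(z+s)-V(z)}{ns}$$
satisfies $\re W\geq1$ in the upper half disc of radius $3$. Its imaginary part is $(f(z+s)-f(z))/(ns)$. The subharmonic function $|\arg W|$ is at most $\min(\pi/2,|\im W|)$, so its vertical limits are at most $\eta$ outside a set of measure $\eta$. Fix $y=\sqrt\eta$. By (\ref{hm}), $|\arg W(x+iy)|\leq C\sqrt\eta$ for $|x|\leq2$. The formula for $V'$ gives $\int_{-2}^2|W(x+iy)|\,dx\leq C\ln(1/\eta)$. Therefore
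$$\int_{-2}^2|\im W(x+iy)|\,dx\leq C\sqrt\eta\,\ln(1/\eta).$$
Since $|V'|\leq Cn/y$ at height $y$, for $-2\leq x_1<x_2\leq2$ we have
$$n\int_{x_1}^{x_2}\im W(x+iy)\,dx=f(x_2+iy)-f(x_1+iy)+O(ns/y).$$
As $s/y\leq\sqrt\eta$, the oscillation of $f(\cdot+iy)$ on $[-2,2]$ is at most $Cn\eta^{1/3}$. Together with (\ref{lift}), this proves (d).
\end{proof}

In several variables, part (i) of the next lemma is a form of the growth estimate of \cite{DF}. Part (ii) says that a function with small increments at most points cannot be much smaller than its central value on a large set. We write $|w|_\infty=\max_j|w_j|$.

\begin{lemma}\label{several}
Let $v\leq0$ be plurisubharmonic in $\{z\in\C^d:|z|_\infty<30\}$, with $e^v$ continuous and $v(0)\geq-n$, where $n>0$.

(i) For $0<\ell\leq1$ and $a>0$, all $t\in[-3,3]^d$ outside a set of measure $C(d)n\ell/a$ satisfy
\begin{align}
\sup_{w\in\C^d,\,|w|_\infty\leq\ell}v(t+w)\leq v(t)+a,\qquad v(t)>-\infty. \label{reg}
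\end{align}

(ii) For each $\gamma\in(0,1]$ there is $\eta=\eta(d,\gamma)\in(0,\gamma]$ with the following property. Suppose that, for some $0<s\leq\eta$,
$$\max_j|v(t+se_j)-v(t)|\leq\eta ns$$
for all $t\in[-3,3]^d$ outside a set $X$ of measure at most $\eta$. Then
$$|\{t\in[-2,2]^d:\ v(t)<v(0)-\gamma n\}|\leq\gamma.$$
\end{lemma}

\begin{proof}
Applying Lemma \ref{one}(a) in one variable after another gives $\int_{[-3,3]^d}|v|\leq Cn$. For a segment $\Gamma$ of length $6$ in $[-3,3]^d$ parallel to an axis, let $n(\Gamma)$ be the mean of $|v|$ on $\Gamma$. Lemma \ref{one} applies on the complexification of $\Gamma$ with any $n>n(\Gamma)$. The integral of $n(\Gamma)$ over all segments with a given direction is at most $Cn$.

Let $v_0=v$ and $v_j(z)=\sup_{|w|\leq\ell}v_{j-1}(z+we_j)$. These functions are plurisubharmonic for $|z|_\infty<29$, and $v\leq v_j\leq0$. We apply Lemma \ref{one}(b) to $v_{j-1}$ on the segments parallel to $e_j$ and integrate. It follows that $v_j\leq v_{j-1}+a/d$ outside a set of measure $Cn\ell/a$. Summing over $j$ proves (i).

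For (ii), we use Lemma \ref{one}(c) in one variable after another, with $2n$ and $\gamma/(4d)$ in place of $n$ and $\gamma$. We find that
$$E=\{t\in[-2,2]^d:\ v(t)\geq v(0)-\gamma n/2\}\qquad\mbox{has measure}\qquad |E|\geq c\gamma^{2d}.$$
For $t\in[-2,2]^d$, let $S_j(t)$ be the supremum of $v$ on the part of the line $t+\R e_j$ in $[-2,2]^d$, minus $v(t)$. Discard the segments $\Gamma$ parallel to $e_j$ for which $n(\Gamma)\geq n\eta^{-1/12}$ or $|X\cap\Gamma|>\eta^{1/2}$. They fill a set of measure at most $C\eta^{1/12}$. On each remaining segment, Lemma \ref{one}(d) applies with $n\eta^{-1/12}$ and $\eta^{1/2}$ in place of $n$ and $\eta$. It bounds the integral of $S_j$ by $Cn\eta^{1/12}$. Consequently,
\begin{align}
|\{S_j>\gamma n/(2d)\}|\leq C\eta^{1/12}/\gamma. \label{flat}
\end{align}

Let $F$ be the set in the conclusion. For $t\in E$ and $t'\in F$, put $t^{(j)}=(t'_1,\dots,t'_j,t_{j+1},\dots,t_d)$. Then $v(t^{(j)})\geq v(t^{(j-1)})-S_j(t^{(j)})$, so $S_j(t^{(j)})>\gamma n/(2d)$ for some $j$. By (\ref{flat}) and Fubini's theorem, $|E||F|\leq C\eta^{1/12}/\gamma$. This gives $|F|\leq\gamma$ if $\eta$ is small.
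\end{proof}

Finally we recall some Floquet theory, which is needed only for Theorem \ref{th2}. For compactly supported $w\in H^{\pm1}(\R^d)$, the transform
$$\widetilde w(\zeta)(y)=\sum_{k\in\Z^d}w(y+k)e^{-i\zeta\cdot(y+k)},\qquad\zeta\in\C^d,$$
is an entire function with values in $H^{\pm1}(\T^d)$, where $\T^d=\R^d/\Z^d$. It turns $\cL_1$ into $\cL(\zeta)=-(\nabla+i\zeta)\cdot A(\nabla+i\zeta)$. For $\beta\in\R^d$, Parseval's identity gives
\begin{align}
\int_{[-\pi,\pi]^d}\|\widetilde w(\xi+i\beta)\|^2_{H^{\pm1}(\T^d)}\,d\xi\asymp\|e^{\beta\cdot x}w\|^2_{H^{\pm1}(\R^d)}. \label{pars}
\end{align}
Zero is a simple isolated eigenvalue of $\cL(0)$. By analytic perturbation theory \cite[Chapter VII]{K}, \cite{CV}, it continues to a holomorphic eigenvalue
\begin{align}
\lambda_1(\zeta)=\widehat A\zeta\cdot\zeta+O(|\zeta|^3), \label{bloch}
\end{align}
where $\widehat A$ is the real, positive definite homogenized matrix. For small $|\zeta|$ and $\kappa$, the resolvent has only the corresponding simple pole, so
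\begin{align}
|\lambda_1(\zeta)-\kappa^2|\,\|g\|_{H^1(\T^d)}\leq C\|(\cL(\zeta)-\kappa^2)g\|_{H^{-1}(\T^d)}. \label{resol}
\end{align}

\section{Lower bounds of nodal sets}

We begin with the interpolation, taking the period equal to one. Let $Y=[0,1]^d$, and let $\|\cdot\|$ be the supremum norm on the space $C(Y)$ of complex continuous functions. Given a positive integer $R$, let $P:\C^d\to C(Y)$ be the Lagrange polynomial, of degree at most $8R$ in each variable, determined by
\begin{align}
P(k)=u(k+\cdot)|_Y\qquad\mbox{for }k\in\Z^d,\ |k|_\infty\leq4R. \label{nodes}
\end{align}
Interpolation at equally spaced nodes is usually unstable. For solutions it is not.

\begin{lemma}\label{interp}
There is $C_0=C_0(d,\Lambda)\geq64d$ such that, if $\cL_1u=0$ and $|u|\leq M$ in $\B_{C_0R}$, then $\|P(z)\|\leq2M$ for all $z\in\C^d$ with $|z|_\infty\leq30R$.
\end{lemma}

\begin{proof}
Let $D_jw=w(\cdot+e_j)-w$. If $w$ is a solution in $\B_r(x)$ and $r\geq4$, then $D_jw$ is a solution in $\B_{r-1}(x)$ by periodicity. Local boundedness and the Caccioppoli inequality give
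$$|D_jw(x)|\leq Cr^{-d/2}\|D_jw\|_{L^2(\B_{r/4}(x))}\leq Cr^{-d/2}\|\nabla w\|_{L^2(\B_{r/2}(x))}\leq\frac{C_1}r\sup_{\B_r(x)}|w|.$$
For a multi-index $\alpha$ with $|\alpha|=m$ and $1\leq m\leq8dR$, we iterate this $m$ times with $r=C_0R/(2m)\geq4$. The result is
$$|D^\alpha u(x)|\leq\Big(\frac{2C_1m}{C_0R}\Big)^mM\qquad\mbox{for }|x|\leq C_0R/2.$$
With $k_0=(-4R,\dots,-4R)$, Newton's form of the Lagrange polynomial is
$$P(z)=\sum_{\alpha\in\{0,\dots,8R\}^d}\ \prod_{j=1}^d\binom{z_j+4R}{\alpha_j}\,(D^\alpha u)(k_0+\cdot).$$
For $|z|_\infty\leq30R$, the product has modulus at most $(34R)^{|\alpha|}/\alpha!$. Since $\sum_{|\alpha|=m}1/\alpha!=d^m/m!$ and $m^m\leq e^mm!$, we get
$$\|P(z)\|\leq M\sum_{m\geq0}(68\,e\,d\,C_1/C_0)^m\leq2M$$
for large $C_0$.
\end{proof}

Suppose that $u(0)\neq0$. Then
\begin{align}
v(z)=\ln\frac{\|P(Rz)\|}{2M} \label{defv}
\end{align}
satisfies the assumptions of Lemma \ref{several} with any $n\geq\ln(2M/|u(0)|)$. Fix $a>0$ and a length $L$ with
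\begin{align}
\max(4e^a,32\sqrt d)\leq L\leq R. \label{range}
\end{align}
We call $t\in[-3,3]^d$ \emph{regular} if it satisfies (\ref{reg}) with $\ell=L/R$.

Let $t$ be regular, $x=Rt$, and let $k$ be the coordinatewise integer part of $x$. The Schwarz lemma gives
$$\|P(k)-P(x)\|\leq2e^aL^{-1}\|P(x)\|\leq\tfrac12\|P(x)\|.$$
Every cell $k'+Y$ that meets $\B_{L/2}(x)$ has $|k'-x|_\infty\leq L$, so $k'$ is a node. Thus (\ref{nodes}) implies
\begin{align}
\tfrac12\|P(x)\|\leq\sup_{k+Y}|u|\leq2\|P(x)\|,\qquad 0<\sup_{\B_{L/2}(x)}|u|\leq2e^a\sup_{k+Y}|u|. \label{transfer}
\end{align}

We can now treat solutions whose growth is bounded above and below by comparable exponents.

\begin{proposition}\label{stable}
For each $\Theta\geq1$ there are positive $m_0$, $\delta_0$, $c$, depending on $d$, $\Lambda$, $\Theta$, with the following property. Let $R$ be a positive integer, $m_0\leq m\leq\delta_0R$, and $\cL_1u=0$ in $\B_{C_0R}$ with $u(0)\neq0$. Assume that, for some $x'$ with $|x'|\leq R$,
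$$\sup_{\B_{C_0R}}|u|\leq e^{\Theta m}|u(0)|,\qquad\sup_{\B_{R/4}(x')}|u|\leq e^{-m}|u(0)|.$$
Then $\cH^{d-1}(Z(u)\cap\B_{C_0R})$ and $|Z_1(u)\cap\B_{C_0R}|$ are both at least $cmR^{d-1}$.
\end{proposition}

\begin{proof}
Define $v$ by (\ref{defv}) with $M=e^{\Theta m}|u(0)|$, and let $n=2\Theta m$. We choose the constants in the following order. Let
$$\gamma=\min\big(1/(4\Theta),\ |\B_{1/8}|/4\big),$$
and let $\eta$ be given by Lemma \ref{several}(ii). Let $C_H$ be the Harnack constant for a ball and its concentric half. Put
$$K=32\ln(4C_H)/\eta,\qquad L=KR/n.$$
By Lemma \ref{several}(i), we can choose $a$, depending only on $d$, $K$ and $\eta$, so that the irregular points have measure at most $\eta/(8d+8)$. Finally we take $m_0\geq2$ large and $\delta_0$ small. Since $L/R=K/n$ and $L\geq K/(2\Theta\delta_0)$, the condition (\ref{range}) holds.

Call $t\in[-3,3]^d$ \emph{nodal} if $u$ has a zero in $\B_{L/4}(Rt)$. We claim that the nodal points have measure greater than $\eta/2$.

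Suppose not. Let $q=\lfloor L/16\rfloor$ and $s=q/R$. Then $ns\geq K/32$, and $s\leq\eta$ for large $m_0$. Assume that $t$ is not nodal and that $t,t+se_1,\dots,t+se_d$ are regular. With $x$ and $k$ as above, the cells $k+Y$ and $k+qe_j+Y$ lie in $\B_{L/8}(x)$. The Harnack inequality and (\ref{transfer}) give
$$|v(t+se_j)-v(t)|\leq\ln(4C_H)\leq\eta ns.$$
The points excluded by our assumptions have measure at most $\eta/2+\eta/8+Cs\leq\eta$. The last term accounts for the shifts that leave $[-3,3]^d$. By Lemma \ref{several}(ii), $v\geq v(0)-\gamma n$ on $[-2,2]^d$ outside a set of measure $\gamma$.

On the other hand, let $t\in\B_{1/8}(x'/R)$ be regular. Its cell $k+Y$ lies in $\B_{R/4}(x')$. By (\ref{transfer}) and $\|P(0)\|\geq|u(0)|$,
$$v(t)\leq v(0)-m+\ln2<v(0)-m/2\leq v(0)-\gamma n.$$
These points have measure at least $4\gamma-\eta>\gamma$. This contradiction proves the claim.

Hence the points that are both regular and nodal have measure at least $\eta/4$. Among the corresponding $x=Rt$, we can select at least $c(R/L)^d$ points for which the balls $\B_{L/2}(x)$ are disjoint. These balls lie in $\B_{C_0R}$. By (\ref{transfer}), Lemma \ref{sign} applies in each of them with $r=L/4$, $T=2e^a$ and $s=1$. Each ball contributes at least $cL^{d-1}$ to both quantities. The total is at least $cR^d/L\geq cmR^{d-1}$.
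\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
The constant $n_0$ will be chosen below. If $n\leq n_0$ and $u(0)=0$, then (\ref{local}) follows from Lemma \ref{sign} with $r=1/4$. Assume therefore that $n\geq n_0$. We look for a ball in which Proposition \ref{stable} applies. Put
$$\tau_0=4^{-d}n,\qquad\tau_1=8\delta/\epsilon.$$
By (\ref{growth}), $\tau_0\leq\tau_1$. Define
$$\omega(r)=\max\Big\{\frac34-r,\ \Big(\frac{\tau_0}{\tau_1}\Big)^{1/d}\Big\},\qquad\Phi(r)=\tau_0\int_0^r\omega^{-d}.$$
Then $\Phi(1/2)\leq n/2$ and $\Phi(7/8)\geq\delta/\epsilon$. The function $\ln M(r)-\Phi(r)$ is at most $\ln M(1/4)$ for $r\leq1/4$. By (\ref{growth}), the same is true for $r\geq7/8$. At $r=1/2$ it is at least $\ln M(1/4)+n/2$. Thus it attains its maximum at some $r_*\in(1/4,7/8)$.

Let $\tau=\Phi'(r_*)$ and $\rho=\omega(r_*)/16\leq1/16$. We have
\begin{align}
\tau\leq\tau_1,\qquad\tau\rho\geq\tau_0/16,\qquad\tau\rho^d=16^{-d}\tau_0. \label{param}
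\end{align}
Since $\omega$ is $1$-Lipschitz, $2^{-d}\tau\leq\Phi'\leq2^d\tau$ on $[r_*-\rho,r_*+\rho]$. The maximality of $r_*$ gives, for $0\leq r\leq\rho$,
\begin{align}
M(r_*+r)\leq e^{2^d\tau r}M(r_*),\qquad M(r_*-r)\leq e^{-2^{-d}\tau r}M(r_*). \label{contact}
\end{align}

By the maximum principle there is $x_*$ with $|x_*|=r_*$ and $|u(x_*)|=M(r_*)$. Set
$$R=\lfloor\rho/(C_0\epsilon)\rfloor,\qquad m=2^{-d-1}\tau\epsilon R,\qquad x'=-Rx_*/r_*.$$
We take $\delta\leq1$. By (\ref{param}), $\rho/\epsilon\geq\tau_0/128$, so $\epsilon R\geq\rho/(2C_0)$ for large $n_0$. By (\ref{contact}), the function $u(x_*+\epsilon\,\cdot)$ satisfies the two growth assumptions of Proposition \ref{stable} with $\Theta=4^{d+1}C_0$. Moreover, (\ref{param}) gives $m\geq c\tau_0$ and $m/R\leq\delta$. We choose $\delta\leq\delta_0$, and $n_0$ so large that $m\geq m_0$. The proposition and a rescaling yield
$$\cH^{d-1}(Z(u)\cap\B_\rho(x_*))\geq cm(\epsilon R)^{d-1}\geq c\tau\rho^d\geq cn.$$
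In the same way, $|Z_\epsilon(u)\cap\B_\rho(x_*)|\geq c\epsilon n$. This completes the proof.
\end{proof}

To apply Theorem \ref{th1} to an eigenfunction, we must show that it is not too small away from the boundary. We first prove a Carleman estimate with a linear weight in a slab. The averaging over circles is the classical device for constant coefficient operators, see \cite[Section 7.3]{H}.

\begin{lemma}\label{slab}
For every sufficiently small $\sigma>0$ there are $C$ and $b_0$, depending on $A$ and $\sigma$, with the following property. Let $0\leq\kappa\leq\sigma\leq s\leq2\sigma$, $|\nu|=1$ and $b\geq b_0$. If $w\in H^1(\R^d)$ has compact support in a slab $\{|\nu\cdot(x-x_0)|\leq b\}$, then
$$\|e^{s\nu\cdot x}w\|_{H^1}\leq Cb\,\|e^{s\nu\cdot x}(\cL_1-\kappa^2)w\|_{H^{-1}}.$$
\end{lemma}

\begin{proof}
We may take $x_0=0$. Let $F=(\cL_1-\kappa^2)w$ and $\zeta=\xi+is\nu$ with $\xi\in[-\pi,\pi]^d$. For $g\in H^1(\T^d)$,
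$$\re\langle(\cL(\zeta)-\kappa^2)g,g\rangle\geq\Lambda^{-1}\|(\nabla+i\xi)g\|_{L^2}^2-5\Lambda\sigma^2\|g\|_{L^2}^2,$$
and $\|(\nabla+i\xi)g\|_{L^2}\geq|\xi|\|g\|_{L^2}$. Hence $\|\widetilde w(\zeta)\|_{H^1}\leq C\|\widetilde F(\zeta)\|_{H^{-1}}$ when $|\xi|\geq4\Lambda\sigma$.

For $|\xi|<4\Lambda\sigma$, consider $p(z)=\lambda_1(\zeta+z\nu)-\kappa^2$ near $z=0$. By (\ref{bloch}), $p''$ is bounded and, for small $\sigma$,
$$\im p'(0)=2s\,\widehat A\nu\cdot\nu+O(\sigma^2)\geq c\sigma.$$
If $|p(0)|\geq2|p'(0)|/b$, then $|p|\geq c\sigma/b$ on the circle $|z|=1/b$, provided that $b_0$ is large. Otherwise the same bound holds on $|z|=3/b$. The function $\|\widetilde w(\zeta+z\nu)\|_{H^1}^2$ is subharmonic in $z$. By (\ref{resol}),
$$\|\widetilde w(\zeta)\|_{H^1}^2\leq Cb^2\sum_{r\in\{1,3\}}\int_0^{2\pi}\|\widetilde F(\zeta+rb^{-1}e^{i\vartheta}\nu)\|_{H^{-1}}^2\,d\vartheta.$$
We integrate in $\xi$ and use (\ref{pars}). The shifts change the weight by a factor $e^{s'\nu\cdot x}$ with $|s'|\leq3/b$. This factor and its gradient are bounded in a unit neighborhood of the slab, which contains the support of $F$. The lemma follows.
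\end{proof}

\begin{proposition}\label{inside}
For every sufficiently small $\sigma>0$ there are positive $r_0$, $\epsilon_0\leq r_0$ and $\kappa_0\leq\sigma$, depending on $A$, $\Omega$, $\sigma$, with the following property. If $u$ solves (\ref{eigen}) with $\epsilon\leq\epsilon_0$ and $\epsilon\sqrt\lambda\leq\kappa_0$, then there is a ball $\B_{r_0}(x_*)\subset\Omega$ such that
$$|u(x_*)|\geq e^{-12\sigma r_0/\epsilon}\sup_\Omega|u|.$$
\end{proposition}

\begin{proof}
We rescale to $U=\epsilon^{-1}\Omega$, so that $\cL_1u=\kappa^2u$ with $\kappa=\epsilon\sqrt\lambda$. Normalize $\|u\|_{L^2(U)}=1$, and write $e(u)=u^2+|\nabla u|^2$. Let $t(x)={\rm dist}(x,\partial U)$ and $T_1=4r_0/\epsilon$. If $r_0$ is small, then $t$ is $C^2$ in $\{0<t<2T_1\}$, with $|\nabla t|=1$ and $|\nabla^2t|\leq C\epsilon$.

Let $K\geq16$ and $T_0$ be large constants. On $[T_0,T_1]$ define
$$\ell(t)=\min(t/8,\ \epsilon^{-1/2}),\qquad\varphi''=K/\ell^2,\qquad\varphi'(T_0)=\sigma,\qquad\varphi(3T_0)=0.$$
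We will fix $K$ first. Then we take $T_0$ large, and $r_0$ and $\epsilon_0$ small, so that $64K/T_0+4Kr_0\leq\sigma$. This ensures that $\sigma\leq\varphi'\leq2\sigma$. We also require $K^{-1/2}\ell$ to exceed a large constant depending on $b_0$ and $\Omega$. Until $K$ is fixed, $C$ and $c$ do not depend on $K$, $T_0$ or $r_0$. We abbreviate $\varphi(t(x))$ to $\varphi$.

Take $x_0$ with $2T_0\leq t(x_0)\leq T_1/2$. Put $\ell=\ell(t(x_0))$, $b=K^{-1/4}\ell$, $\nu=\nabla t(x_0)$ and $r(x)=t(x)-t(x_0)$. Since $\epsilon\ell^2\leq1$,
\begin{align}
|r(x)-\nu\cdot(x-x_0)|\leq C\qquad\mbox{in }\B_{2\ell}(x_0). \label{taylor}
\end{align}
Consider the sets
$$G(x_0)=\B_{\ell/2}(x_0)\cap\{|r|<K^{-1/2}\ell\},\qquad G'(x_0)=\B_\ell(x_0)\cap\{|r|<b\},$$
and the affine function $\psi(x)=\varphi(t(x_0))+\varphi'(t(x_0))\,\nu\cdot(x-x_0)$. The function $\ell(t)$ is $\frac18$-Lipschitz. So (\ref{taylor}) and Taylor's formula give
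\begin{align}
cKr^2/\ell^2-C\leq\varphi-\psi\leq CKr^2/\ell^2+C\qquad\mbox{in }\B_\ell(x_0). \label{convex}
\end{align}

Let $\chi=\chi_0(|x-x_0|/\ell)\,\chi_0(|r|/b)$, where $\chi_0$ is smooth, equals $1$ on $[0,\frac12]$ and vanishes on $[1,\infty)$. Then $\chi=1$ on $G(x_0)$, and
$$|\nabla\chi|\leq C\ell^{-1}+Cb^{-1}\mathbf 1_{\{|r|\geq b/2\}}.$$
By (\ref{taylor}), $\chi u$ is supported in the slab $\{|\nu\cdot(x-x_0)|\leq2b\}$. It satisfies
$$(\cL_1-\kappa^2)(\chi u)=-A\nabla\chi\cdot\nabla u-{\rm div}(uA\nabla\chi).$$
Lemma \ref{slab} with $s=\varphi'(t(x_0))$ and (\ref{convex}) yield
\begin{align}
\int_{G(x_0)}e^{2\varphi}e(u)&\leq Cb^2\int e^{2\psi}|\nabla\chi|^2e(u)\nonumber\\
&\leq C\big(K^{-1/2}+e^{-c\sqrt K}\big)\int_{G'(x_0)}e^{2\varphi}e(u)\leq CK^{-1/2}\int_{G'(x_0)}e^{2\varphi}e(u). \label{box}
\end{align}

We multiply (\ref{box}) by $\ell(t(x_0))^{-d}$ and integrate over all admissible $x_0$. To evaluate the two sides, fix $x$, let $\ell_x=\ell(t(x))$, and use (\ref{taylor}) centered at $x$. If $3T_0\leq t(x)\leq T_1/3$, the centers $x_0$ with $x\in G(x_0)$ have measure at least $cK^{-1/2}\ell_x^d$. For every $x$, the centers with $x\in G'(x_0)$ have measure at most $CK^{-1/4}\ell_x^d$. In both cases $\ell(t(x_0))$ is comparable to $\ell_x$. Writing $I(t_1,t_2)=\int_{\{t_1<t<t_2\}}e^{2\varphi}e(u)$, we obtain
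$$I(3T_0,T_1/3)\leq CK^{-1/4}I(T_0,T_1).$$
We now fix $K$ so that $CK^{-1/4}\leq1/2$. Then
$$I(3T_0,T_1/3)\leq I(T_0,3T_0)+I(T_1/3,T_1).$$

The weight $\varphi$ is increasing, vanishes at $3T_0$ and is at most $2\sigma T_1$. It follows that
$$1=\int_Uu^2\leq2\int_{\{t<3T_0\}}e(u)+2e^{4\sigma T_1}\int_{\{t>T_1/3\}}e(u).$$
We have $\int_U|\nabla u|^2\leq\Lambda\kappa^2$. By Hardy's inequality, the first term on the right is at most $CT_0^2\kappa^2$, which is less than $1/2$ for small $\kappa_0$. The Caccioppoli inequality then gives
$$\int_{\{t>T_1/4\}}u^2\geq ce^{-4\sigma T_1}.$$
Since $|U|\leq C\epsilon^{-d}$, there is a point with $t>T_1/4$ at which $|u|\geq c\epsilon^{d/2}e^{-2\sigma T_1}$. Local boundedness on unit balls, up to the boundary, gives $\sup_U|u|\leq C$. For small $\epsilon_0$, the value of $|u|$ at this point is therefore at least $e^{-3\sigma T_1}\sup_U|u|$. Scaling back finishes the proof.
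\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
Let $\delta$ and $n_0$ be the constants of Theorem \ref{th1} in dimension $d+1$. Apply Proposition \ref{inside} with a small $\sigma\leq\delta/13$. We take $\lambda_0\geq\kappa_0^2\epsilon_0^{-2}$, so that the assumption on $\lambda$ implies $\epsilon\leq\epsilon_0$. In the unit ball of $\R^{d+1}$, define
$$w(x,x_{d+1})=u(x_*+r_0x)\,e^{r_0\sqrt\lambda\,x_{d+1}}.$$
This function solves the homogeneous equation for a translate of ${\rm diag}(A,1)$, with period $\epsilon'=\epsilon/r_0\leq1$. Let $M(r)=\sup_{\B_r}|w|$. Since $\epsilon\sqrt\lambda\leq\sigma$,
$$M(1)\leq e^{r_0\sqrt\lambda}\sup_\Omega|u|\leq e^{13\sigma/\epsilon'}|w(0)|\leq e^{\delta/\epsilon'}M(1/4).$$
A shift by $1/4$ in $x_{d+1}$ shows that $M(1/2)\geq e^{r_0\sqrt\lambda/4}M(1/4)$. We increase $\lambda_0$ so that $r_0\sqrt{\lambda_0}/4\geq n_0$. Theorem \ref{th1} gives $\cH^d(Z(w)\cap\B_1)\geq cr_0\sqrt\lambda$. The set $Z(w)$ is a cylinder over a dilate of $Z(u)$. Hence
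$$\cH^{d-1}(Z(u)\cap\B_{r_0}(x_*))\geq cr_0^d\sqrt\lambda,$$
which proves (\ref{global}).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
By Theorem \ref{th2}, we may assume that $\kappa=\epsilon\sqrt\lambda>\kappa_0$. We use Logunov's theorem \cite{Lo} in the following form. On a closed smooth Riemannian manifold of dimension $d+1\geq3$ there are $r_1,c>0$ such that, if a harmonic function in a ball of radius $r\leq r_1$ vanishes at the center, then its nodal set in that ball has $\cH^d$ measure at least $cr^d$.

Let $\bar A={\rm diag}(A,1)$. The function $u(\epsilon x)e^{\kappa x_{d+1}}$ is harmonic for the metric $(\det\bar A)^{1/(d-1)}\bar A^{-1}$. This is a fixed smooth metric on $\T^{d+1}$. We apply the theorem with a radius $c/\kappa\leq r_1$, which is possible because $\kappa>\kappa_0$. It follows that
\begin{align}
\cH^{d-1}\big(Z(u)\cap\B_{1/\sqrt\lambda}(x_0)\big)\geq c\lambda^{(1-d)/2} \label{wave}
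\end{align}
whenever $u(x_0)=0$ and the ball lies in $\Omega$.

If $u$ has no zero in a ball of radius $r$ in $\Omega$, we test (\ref{eigen}) with $\chi^2/u$, where $\chi$ is a cutoff supported in that ball. This gives $\lambda\leq Cr^{-2}$. So every ball of radius $C/\sqrt\lambda$ in $\Omega$ contains a zero. For large $\lambda_0$ we can therefore find at least $c\lambda^{d/2}$ disjoint balls as in (\ref{wave}). Summing over them gives (\ref{global}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th3}]
Let $\theta=1/(8C_0)$ and $R=\lfloor1/(2C_0\epsilon)\rfloor$. Let $L=L(d,\Lambda)$ be a large constant. If $R<L$, then $\epsilon\geq c$ and there is nothing to prove. Otherwise choose $x_*\in\overline{\B_\theta}$ with $|u(x_*)|=M(\theta)$, and note that $\B_\theta\subset\B_{\epsilon R}(x_*)$. We form the function (\ref{defv}) for $u_*=u(x_*+\epsilon\,\cdot)$, with $M=M(1)$ and $n=\ln(2M(1)/M(\theta))$. Regular points are defined with $a=1$.

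If $u_*$ has a zero within distance $1$ of $x=Rt$, the H\"older estimate gives
$$\sup_{k+Y}|u_*|\leq CL^{-\alpha}\sup_{\B_{L/2}(x)}|u_*|$$
with $\alpha=\alpha(d,\Lambda)>0$. For large $L$ this is incompatible with (\ref{transfer}), so $t$ is not regular. By Lemma \ref{several}(i), such points $t$ have measure at most $CnL/R$. Scaling back gives $|Z_\epsilon(u)\cap\B_\theta|\leq C(\epsilon R)^dn/R\leq C\epsilon n$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKS} S. Armstrong, T. Kuusi and C. Smart, Large-scale analyticity and unique continuation for periodic elliptic equations, Comm. Pure Appl. Math. 76 (2023).

\bibitem{AKS2} S. Armstrong, T. Kuusi and C. Smart, Optimal unique continuation for periodic elliptic equations on large scales, arXiv:2107.14248.

\bibitem{B} J. Br\"uning, \"Uber Knoten von Eigenfunktionen des Laplace--Beltrami-Operators, Math. Z. 158 (1978).

\bibitem{CM} T. H. Colding and W. P. Minicozzi II, Lower bounds for nodal sets of eigenfunctions, Comm. Math. Phys. 306 (2011).

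\bibitem{CV} C. Conca and M. Vanninathan, Homogenization of periodic structures via Bloch decomposition, SIAM J. Appl. Math. 57 (1997).

\bibitem{DF} H. Donnelly and C. Fefferman, Nodal sets of eigenfunctions on Riemannian manifolds, Invent. Math. 93 (1988).

\bibitem{F} N. Filonov, Second-order elliptic equation of divergence form having a compactly supported solution, J. Math. Sci. 106 (2001).

\bibitem{GT} D. Gilbarg and N. Trudinger, Elliptic Partial Differential Equations of Second Order, Springer, 2001.

\bibitem{GM} M. Guadie and E. Malinnikova, On three balls theorem for discrete harmonic functions, Comput. Methods Funct. Theory 14 (2014).

\bibitem{H} L. H\"ormander, The Analysis of Linear Partial Differential Operators I, Springer, 1983.

\bibitem{K} T. Kato, Perturbation Theory for Linear Operators, Springer, 1995.

\bibitem{KZ} C. Kenig and J. Zhu, Propagation of smallness in elliptic periodic homogenization, SIAM J. Math. Anal. 53 (2021).

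\bibitem{KZZ} C. Kenig, J. Zhu and J. Zhuge, Doubling inequalities and nodal sets in periodic elliptic homogenization, Comm. Partial Differential Equations 47 (2022).

\bibitem{LS} F. Lin and Z. Shen, Nodal sets and doubling conditions in elliptic homogenization, Acta Math. Sin. (Engl. Ser.) 35 (2019).

\bibitem{Lo} A. Logunov, Nodal sets of Laplace eigenfunctions: proof of Nadirashvili's conjecture and of the lower bound in Yau's conjecture, Ann. of Math. 187 (2018).

\bibitem{LPS} A. Logunov, Lakshmi Priya M. E. and A. Sartori, Almost sharp lower bound for the nodal volume of harmonic functions, Comm. Pure Appl. Math. 77 (2024).

\bibitem{Lb} Lower bound of nodal sets in elliptic homogenization and functions with strong maximum principle, preprint, arXiv:2512.12305.

\bibitem{N} N. Nadirashvili, Geometry of nodal sets and multiplicity of eigenvalues, Current Developments in Mathematics, 1997.

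\bibitem{R} T. Ransford, Potential Theory in the Complex Plane, Cambridge University Press, 1995.

\bibitem{SZ} C. D. Sogge and S. Zelditch, Lower bounds on the Hausdorff measure of nodal sets, Math. Res. Lett. 18 (2011).

\bibitem{W} Z. Wang, Sharp lower bounds for the volumes of nodal and positivity sets of harmonic functions, arXiv:2609.11444.

\bibitem{Y} S.-T. Yau, Problem section, in Seminar on Differential Geometry, Ann. of Math. Stud. 102, Princeton University Press, 1982.

\end{thebibliography}
\end{document}
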